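\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{exa}{Example}[section]
\numberwithin{equation}{section}

\renewcommand{\a}{\alpha}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\fa}{\varphi}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\ze}{\zeta}
\newcommand{\De}{\Delta}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\PP}{\mathsf P}
\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\T{{\mathbb T}}
\allowdisplaybreaks

\title{Motion by mean curvature from symmetric Glauber-Kawasaki dynamics
in the whole polynomial range}
\author{Claude}
\date{Autonomous unpublished manuscript}

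\begin{document}
\maketitle

\begin{abstract}
\noindent
We consider the Glauber-Kawasaki dynamics on a lattice torus of size $N$ in
dimension $d\ge2$, with exchanges at rate $N^2$ and flips at rate $K$.
The flip rates are bistable, attractive, and invariant under the exchange of
particles and holes combined with a point reflection. We prove that the
interface between the two phases moves by mean curvature, for all times in the
level-set sense, whenever $N^\de\le K\le N^{2-\de}$ for some $\de>0$.
The upper exponent is that at which the width of the interface reaches the
lattice spacing. In most of this range, a crude bound on the effect of
correlations is much larger than the curvature. We show by an induction on
scales that the symmetry cancels this effect to all orders.
\end{abstract}

\section{Introduction}

The Glauber-Kawasaki dynamics is the simple exclusion process on a lattice
torus of size $N$, with exchanges at rate $N^2$, on which creation and
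annihilation of particles at rate $K$ are superposed. If the latter favor two
densities equally, the system separates into a sparse and a dense phase, with
a transition layer about $N/\sqrt K$ sites wide. This layer is thin on the
macroscopic scale if $K\gg1$, and thick on the scale of the lattice if
$K\ll N^2$. Motion by mean curvature is the natural candidate for its
evolution in this range, but the available derivations concern the lower end
of the range.

This paper derives the motion by mean curvature for
$N^\de\le K\le N^{2-\de}$, with $\de>0$ arbitrary, when the flip rates are
attractive and treat the two phases symmetrically. In other words, the size of
the system may be an arbitrarily large power of the width of the layer.

\subsection{Known results on hydrodynamic and sharp interface limits}

Let $\T_N^d=(\Z/N\Z)^d$, $d\ge2$. We consider the Markov process $\eta^N(t)$
on $\{0,1\}^{\T_N^d}$ with generator $L_N=N^2L_K+KL_G$, where
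\begin{align*}
L_KF(\eta)&=\frac12\sum_{|x-y|=1}\{F(\eta^{x,y})-F(\eta)\},&
L_GF(\eta)&=\sum_x c(\tau_x\eta)\{F(\eta^x)-F(\eta)\}.
\end{align*}
Here $\eta^{x,y}$ is $\eta$ with the values at $x$ and $y$ exchanged,
$\eta^x$ is $\eta$ flipped at $x$, and $\tau_x$ is the translation.
The flip rate is $c(\eta)=c^+(\eta)(1-\eta_0)+c^-(\eta)\eta_0$, with
nonnegative local functions $c^\pm$ which do not depend on $\eta_0$.
Let $\nu_\rho$ be the product measure with mean $\rho$, constant or not, and
set
$$
f(\rho)=E^{\nu_\rho}[(1-2\eta_0)c(\eta)],\qquad
\a^N(t,dv)=\frac1{N^d}\sum_x\eta_x^N(t)\de_{x/N}(dv).
$$

For fixed $K$, De Masi et al.\ \cite{DFL} showed that $\a^N$ converges to the
solution of $\partial_t\rho=\De\rho+Kf(\rho)$ on $\T^d$. If $f$ is bistable
and balanced, this is the Allen-Cahn equation, and its limit as $K\to\infty$
is the motion by mean curvature. Funaki and Tsunoda \cite{FT} took the two
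limits together, for $K\le\text{const}\times(\log N)^{1/2}$ and as long as the
flow is smooth.

To describe the flow for all times, let $\psi_0\in C(\T^d)$ and let $\psi$ be
the unique viscosity solution \cite{CGG,ES} of
\begin{equation}\label{eq:ls}
\partial_t\psi=\De\psi-\frac{D^2\psi(\nabla\psi,\nabla\psi)}{|\nabla\psi|^2},
\qquad \psi(0)=\psi_0.
\end{equation}
The sets $\Ga_t=\{\psi(t,\cdot)=0\}$ form the level-set flow of $\Ga_0$.
If $\Ga_0$ is a smooth hypersurface, they coincide with the classical motion
by mean curvature up to its first singular time.

\subsection{Our model and main result}

We assume the following five conditions.
\begin{itemize}
\item[(A1)] $f$ has exactly three zeros $\a_1<\a_*<\a_2$ in $[0,1]$. They lie
in $(0,1)$, and $f'(\a_1),f'(\a_2)<0$.
\item[(A2)] $c^+$ is increasing and $c^-$ is decreasing in $\eta$.
\item[(A3)] $c(\check\eta)=c(\eta)$, where $\check\eta_x=1-\eta_{-x}$.
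\item[(A4)] $\eta^N(0)$ has a product law with means $\rho_0^N(x/N)$. On each
compact subset of $\{\psi_0<0\}$ we have $\limsup_N\sup\rho_0^N<1/2$, and on
each compact subset of $\{\psi_0>0\}$ we have $\liminf_N\inf\rho_0^N>1/2$.
\item[(A5)] $N^\de\le K\le N^{2-\de}$ for some $\de>0$.
\end{itemize}
The condition (A3) gives $f(1-\rho)=-f(\rho)$, so that $\a_*=1/2$ and $f$ is
balanced.

\begin{exa}
Let $\sigma_x=2\eta_x-1$ and $1/2<\vartheta<1$. The rates
$$
c^\pm(\eta)=(1\pm\vartheta\sigma_{-e_1})(1\pm\vartheta\sigma_{e_1})
$$
of \cite{DFL,FLS} satisfy {\rm (A1)--(A3)}, with
$f(\rho)=(2\vartheta-1)(2\rho-1)-\vartheta^2(2\rho-1)^3$.
\end{exa}

Set $\chi(t,v)=\a_1$ if $\psi(t,v)<0$ and $\chi(t,v)=\a_2$ if $\psi(t,v)>0$.
Let $u^N(t,v)$ be the local density of $\eta^N(t)$, averaged with Gaussian
weights over about $(N/\sqrt K)^{3/4}$ lattice spacings around $Nv$; the
precise definition is \eqref{eq:u}. Our main result is the following.

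\begin{theorem}\label{thm:main}
Assume {\rm (A1)--(A5)}. There is $c>0$ such that, for every compact set
$\mathcal C\subset\{(t,v):t>0,\ \psi(t,v)\ne0\}$ and every $A>0$,
$$
P\Big(\sup_{(t,v)\in\mathcal C}|u^N(t,v)-\chi(t,v)|>N^{-c}\Big)\le N^{-A}
$$
for all large $N$.
\end{theorem}

Since $0\le u^N\le1$, and $\a^N(t)$ and $u^N(t,v)dv$ are asymptotically equal
in the weak topology, we obtain the hydrodynamic limit in its usual form.

\begin{cor}
If $t>0$ and $\Ga_t$ has Lebesgue measure zero, then
$\lan\a^N(t),\fa\ran\to\lan\chi(t),\fa\ran$ in probability for every
$\fa\in C(\T^d)$. In particular, this holds as long as $\Ga_t$ is a smooth
motion by mean curvature.
\end{cor}

Let us explain the difficulty; this paragraph is heuristic. Take the width of
the layer as the unit of length. The lattice spacing is then $\e=\sqrt K/N$,
and the curvature is of order $1/\sqrt K$. Correlations between neighboring
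sites correct the reaction term at order $\e^2$, up to a logarithm if $d=2$.
This exceeds the curvature once $K\gg N^{4/3}$, and for $K$ close to $N^2$ the
curvature is smaller than a very high power of $\e$. Estimating the
correlations is therefore not enough: their effect has to cancel to
arbitrarily high order. Moreover, for $d=2$ and $K\gg N^{4/3}$ the interface
should fluctuate by much more than its width, so that no deterministic profile
describes the layer. The condition (A3) forbids a flat interface to move. What
we have to prove is that the response to a very small curvature is still the
one predicted by the Allen-Cahn equation.

The proof of Theorem \ref{thm:main} has three parts. In Sections \ref{sec:2}
and \ref{sec:3}, we attach a height function to a nearly flat interface. We
show that, up to errors smaller than any power of $\e$, the height has a
finite memory, and that its moments after one time step are polynomials of
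bounded degree in the initial height. Section \ref{sec:4} propagates this
polynomial structure from one scale to the next. By Markov's inequality, a
polynomial of bounded degree which is small on a ball has a small Lipschitz
constant there. Hence the systematic error in the motion of the height, which
vanishes for flat interfaces by (A3), is at most a small multiple of the
deviation from flatness. This keeps it from growing with the scale. No
coefficient of any expansion has to be computed. Section \ref{sec:5} turns to
curved interfaces, and is the only place where (A2) is used.

The motion by mean curvature was first derived from the Glauber-Kawasaki
dynamics by Bonaventura \cite{Bo} and by Katsoulakis and Souganidis \cite{KS}.
The latter work goes past singularities and allows $K$ to be a certain power
of $N$, dictated by estimates on correlation functions. The entropy method of
\cite{FT} was extended to other exchange dynamics in \cite{EFHPS,FMST,F}.
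Etheridge et al.\ \cite{EFP}, Huang and Durrett \cite{HD} and Hughes and Lin
\cite{HL} use duality, in regimes where the dual process is close to a
branching Brownian motion. In all these works the system is compared with a
deterministic equation or with independent branching particles, and the
remaining correlations are treated as an error. The interest of the rates
$K=N^b$ with large $b<2$ is pointed out by Funaki et al.\ \cite{FLS}.

We use several known ideas. Proposition \ref{prop:hydro} is a quantitative
form of the superexponential estimate of \cite{KOV}. The identity
\eqref{eq:MZ} is the projection formalism of Mori \cite{Mo} and Zwanzig
\cite{Zw}. The induction on scales is in the spirit of renormalization
arguments such as \cite{BK}. Restarting the process by monotonicity goes back
to \cite{KS}, and the passage from smooth barriers to the level-set flow to
\cite{I93,BS}.

Finally, we state what is not proved. We do not treat fixed microscopic rates,
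that is, $K$ of order $N^2$. There the limit should be an anisotropic flow of
the kind discussed by Spohn \cite{Sp}. Nor do we treat rates which are
balanced but violate (A3); for these we expect a flat interface to move, and
the conclusion to fail in general for large $K$.

\section{The dynamics on the scale of the interface}\label{sec:2}

In this section we fix the scales and prove two estimates for times of
logarithmic length.

\subsection{Rescaling and conventions}

Set $\e=\sqrt K/N$ and $L=\sqrt K$. By (A5),
\begin{equation}\label{eq:L}
\e\le N^{-\de/2},\qquad \e^{-\de/2}\le L\le\e^{-2/\de}.
\end{equation}
We multiply macroscopic lengths by $L$ and times by $K$. The process, now
denoted by $\eta_t$, lives on $\e\Z^d$ modulo $L$ and has generator
$\e^{-2}L_K+L_G$. Until Section \ref{sec:5} we work on the infinite lattice
$\e\Z^d$, and write $P_t$ for the semigroup. Let $\hat\eta$ be the step
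function equal to $\eta_z$ on the cube of side $\e$ centered at $z$. With
$b=\e^{1/4}$, define
\begin{equation}\label{eq:u}
u(\eta)=e^{b^2\De}\hat\eta=\sum_{z'}p(\cdot,z')\eta_{z'},\qquad
u_t=u(\eta_t),\qquad u^N(t,v)=u_{Kt}(Lv).
\end{equation}
For each $z\in\R^d$, $p(z,\cdot)$ is a probability on the lattice.

Put $\ell=\log(1/\e)$. We write $X\ls Y$ if $|X|\le\ell^CY$ for some constant
$C$ and all small $\e$. If a hypothesis contains $\ls$, its exponent is
arbitrary, and the exponents in the conclusion may depend on it. A quantity is
\emph{negligible} if it is $O(\e^A)$ for every $A$. An event holds \emph{with
overwhelming probability} (w.o.p.) if its complement has negligible
probability. All statements are uniform in the initial states, points, times
and directions involved.

Let $\Phi_t$ be the flow of $\partial_tu=\De u+f(u)$. Let $U$ be the
increasing solution of $U''+f(U)=0$ with $U(-\infty)=\a_1$, $U(\infty)=\a_2$
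and $U(0)=1/2$. Then $U(-y)=1-U(y)$, and the derivatives of $U$ decay
exponentially. The semigroup $S_t$ generated by $\partial_y^2+f'(U)$ satisfies
\begin{equation}\label{eq:gap}
\Big\|S_t\phi-\frac{\lan U',\phi\ran}{\|U'\|_2^2}\,U'\Big\|_\infty
\le Ce^{-\ga t}\|\phi\|_\infty
\end{equation}
for some $0<\ga<|f'(\a_1)|$; see \cite{Sa} or Section 5.4 of \cite{He}.

We use the graphical construction. Each bond exchanges its two values at rate
$\e^{-2}$. Each site receives marks at rate $\bar c=\max c^++\max c^-$, and at
a mark it is updated as a function of a uniform random variable and of $k_0$
nearby sites. Under (A2), the updates can be chosen order preserving. Tracing
a finite set $S$ of sites backward for a time $t$, we obtain a set $I_t(S)$
whose initial values determine $\eta_t$ on $S$. Let $C_0=\bar ck_0$.

Our parameters are
\begin{gather*}
c_0=\frac1{20d},\qquad \beta=\min\Big\{\frac{c_0}2,\frac\de{10}\Big\},\qquad
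r=\e^\beta,\qquad \tau=a\ell,\\
\ze=\e^{\ga a/8},\qquad \theta=\ze^2r,\qquad\theta_0=\ze^4r,
\end{gather*}
where $a>0$ is so small that $\|f'\|_\infty a\le c_0$, $C_0a\le\beta/2$ and
$\ga a\le2\beta$. Thus
\begin{equation}\label{eq:par}
e^{-\ga\tau/2}=\ze^4,\qquad
\sqrt b+L^{-1}\le\theta_0,\qquad \e^{c_0}\le r^2\le\theta_0.
\end{equation}
The time $\tau$ will be our elementary time step, $r$ the admissible slope of
an interface, and $\ze$ the small factor gained in each estimate.

\begin{lem}\label{lem:dual}
We have $E|I_t(S)|^k\le C_k|S|^ke^{C_0kt}$. Moreover, w.o.p., $I_t(\{z\})$
stays within distance $\ell^2$ of $z$ for all $t\le\tau$.
\end{lem}

\begin{proof}
The size of $I_t(S)$ is dominated by a pure birth process in which each
individual has $k_0$ children at rate $\bar c$. This gives the first claim.
Each line of descent performs a random walk with steps $\e$ at rate
$2d\e^{-2}$, with additional steps $O(\e)$ at the marks. By a first moment
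bound and the exponential Chebyshev inequality, the probability that some line
travels a distance $\ell^2$ is at most $Ce^{C\tau-c\ell^2}$.
\end{proof}

Likewise, for $t\le\tau$, the value of $\Phi_tu$ at $z$ depends only
negligibly on $u$ outside the ball of radius $\ell^2$ around $z$. We refer to
these two facts as \emph{finite speed}.

We only consider times up to a power of $1/\e$. By finite speed, what happens
in a ball of radius $\e^{-C}$ then depends only negligibly on the data outside
a ball of radius $\e^{-C'}$. Accordingly, when we say that a bound holds
w.o.p.\ on $\R^d$, we mean that it holds w.o.p.\ on each ball of radius
$\e^{-C}$, for every $C$. This suffices for restarting the process; see also
Lemma \ref{lem:ext}. All our random variables are bounded by powers of $1/\e$,
so events of negligible probability are dropped from expectations without
comment.

\subsection{Comparison with the Allen-Cahn equation}

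\begin{prop}\label{prop:hydro}
For every initial configuration, w.o.p.,
$|u_t-\Phi_tu_0|\le\e^{c_0}$ for all $t\le\tau$.
\end{prop}

\begin{proof}
By finite speed, we may work on a torus $\mathcal T$ of side about $\ell^3$,
with $V\ls\e^{-d}$ sites. Let $F(\eta)=(1-2\eta_0)c(\eta)$, let $\hat F$ be
the step function built from its translates, and set
$\mathcal A=e^{b^2\De}\hat F-f(u)$. We first show that, w.o.p.,
\begin{equation}\label{eq:A}
\int_0^\tau\!\!\int_{\mathcal T}\mathcal A(\eta_t,z)^2\,dz\,dt\ls b.
\end{equation}

Suppose that $F$ depends on the sites $a_1,\dots,a_k$, and let
$Z,Z_1,\dots,Z_k$ be independent with law $p(z,\cdot)$. Then $\mathcal A(z)$
is the mean of
$$
F(\eta_{Z+a_1},\dots,\eta_{Z+a_k})-F(\eta_{Z_1},\dots,\eta_{Z_k}),
$$
and $\mathcal A(z)^2$ is the mean of the product $\Psi$ of two independent
copies of this difference. Except with probability $C(\e/b)^d$, the $4k$ sites
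involved are distinct. In that case $\Psi$ changes sign under the permutation
$\pi$ which exchanges $Z+a_i$ and $Z_i$, $1\le i\le k$, in the first copy.
Thus $|\lan\Psi\phi,\phi\ran|\le C\|\phi-\phi\circ\pi\|$ for every unit vector
$\phi\in L^2(\nu_{1/2})$. Write $\pi$ as a product of nearest neighbor
exchanges, whose number has mean $O(b/\e)$, and sum over the lattice
translates. With $\mathcal D(\phi)=-\lan L_K\phi,\phi\ran$, the Schwarz
inequality gives
$$
\e^{-d}\int_{\mathcal T}\lan\mathcal A(z)^2\phi,\phi\ran\,dz
\le CV(\e/b)^d+C(b/\e)\sqrt{V\mathcal D(\phi)}.
$$
Since $\lan L_G\phi,\phi\ran\le CV$, the quadratic form of
$\e^{-2}L_K+L_G+b^{-1}\e^{-d}\int\mathcal A^2dz$ is bounded above by $CV$.
The initial law has density at most $2^V$ with respect to $\nu_{1/2}$. The
Feynman-Kac bound (\cite{KL}, Appendix 1, Section 7) and Chebyshev's
inequality give \eqref{eq:A} with probability at least $1-e^{-V}$.

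The fourth derivatives of $u$ are $O(b^{-4})$, so that
$$
du=\{\De u+f(u)+\mathcal A+O(\e)\}dt+dM
$$
with a martingale $M$. We apply Duhamel's formula. For fixed $(t,z)$, the
stochastic integral $\int_0^te^{(t-s)\De}dM_s(z)$ has jumps $O((\e/b)^d)$ and
predictable quadratic variation $O(\tau\e^db^{-d-2})=O(\tau\e)$. By
Bernstein's inequality it is $\ls\e^{1/2}$ w.o.p., and a union bound over a
fine grid makes this uniform in $(t,z)$. For the term with $\mathcal A$, we
treat $t-s<b^{1/d}$ trivially and use \eqref{eq:A} on the rest:
$$
\int_0^te^{(t-s)\De}|\mathcal A(\eta_s)|\,ds\ls b^{1/d}+b^{-1/4}b^{1/2}
\ls\e^{1/8d}.
$$
Gronwall's inequality costs a factor
$e^{\|f'\|_\infty\tau}\le\e^{-c_0}$, and $1/8d>2c_0$.
\end{proof}

We often use without comment that, if $\eta$ has the law $\nu_\rho$, then
w.o.p.\ $|u(\eta)-e^{b^2\De}\hat\rho|\le\e^{1/2}$. This is Hoeffding's
inequality.

\subsection{Resampling at the mesoscopic scale}

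Proposition \ref{prop:hydro} is accurate only up to a fixed power of $\e$.
The next lemma will allow us to forget the microscopic details of a
configuration up to an arbitrary power. Define
$$
\Pi_0F(\eta)=E^{\nu_{u(\eta)}}[F],\qquad s=\e^{c_0},\qquad
B_0=(1-\Pi_0)P_s.
$$
Let $\|F\|_k$ be the infimum of
$\sum_i\|g_i\|_\infty(1+|\mathrm{supp}\,g_i|)^k$ over all representations
$F=\sum_ig_i$ by local functions. Note that $\|F\|_\infty\le\|F\|_0$.

\begin{lem}\label{lem:resample}
For every $M\ge1$ and $t\le\tau$,
$\|B_0^MP_tF\|_0\le C_M\e^{c_0M/2}\|F\|_{2M}$.
\end{lem}

\begin{proof}
Lemma \ref{lem:dual} gives $\|P_tF\|_k\le C_ke^{C_0kt}\|F\|_k$, and
$e^{2C_0\tau}\le\e^{-c_0/2}$. It is therefore enough to prove
$\|B_0g\|_k\le C_k\e^{c_0}j^{k+2}$ for a function $g$ of $j\ge1$ sites with
$|g|\le1$.

The operator $\Pi_0$ replaces each argument $\eta_z$ of a local function by
$\eta_{z'}$, where the $z'$ are independent with laws $p(z,\cdot)$. Hence it
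does not increase $\|\cdot\|_k$. The backward paths of the $j$ sites meet a
mark within time $s$ with probability at most $Cjs$, and this event
contributes at most $C_ksj^{k+1}$. We may thus drop the flips. It remains to
show that the positions $X=(X^1,\dots,X^j)$ of $j$ stirring particles at time
$s$, and their independent displacements by the kernel $p$, have laws within
$Cj^2\e^{c_0}$ in total variation.

Put $s'=\e^{1/3}$ and $\varrho=\e^{1/8}$. By Liggett's inequality
(\cite{Li}, Proposition VIII.1.7), two stirring particles satisfy
$P(X^1,X^2\in Q)\le P(X^1\in Q)P(X^2\in Q)$ for every cube $Q$. Summing over
cubes of side $C\varrho$, we see that at time $s-s'$ some pair is within
distance $\varrho$ with probability at most
$Cj^2(\varrho/\sqrt s)^d\le Cj^2\e^{c_0}$. Otherwise, since
$\sqrt{s'}=\e^{1/6}$, the particles w.o.p.\ do not meet during the remaining
time $s'$, and they move as independent random walks. Displacing the endpoint
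of such a walk by a vector of mean size $O(b)$ changes its law by
$O(b/\sqrt{s'})=O(\e^{1/12})$.
\end{proof}

\section{The height of a nearly flat interface}\label{sec:3}

We now follow an interface which is nearly orthogonal to a fixed unit vector
$e$. We write $z=(x,y)$ with $y=z\cdot e$ and $x\in e^\perp\cong\R^{d-1}$.
The main result of this section is Proposition \ref{prop:memory}.

\subsection{The height process}

For a Borel function $h$ on $\R^{d-1}$, define
$$
[h]=\sup_{x,x'}\frac{|h(x)-h(x')|}{1+|x-x'|},\qquad
\rho_h=e^{b\De}\big(U(y-h(x))\big),\qquad Q_th=e^{t\tau\De}h.
$$
We write $[h]_S$ if $x,x'$ are restricted to $S$. Note that $[Q_th]\le[h]$.
A function on $S$ extends to $\R^{d-1}$ without increasing the seminorm, by
McShane's formula.

A \emph{state} is a pair $(\eta,h)$. It is \emph{good} if
$$
[h]\ls r\qquad\text{and}\qquad|u(\eta)-\rho_h|\ls\theta.
$$
If $[h]\ls r$ and $\eta$ has the law $\nu_{\rho_h}$, then $(\eta,h)$ is good
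w.o.p., because $\rho_h$ varies on the scale $\sqrt b\gg b$. We update the
height by one step of Newton's method:
\begin{equation}\label{eq:R}
R(\eta,h)(x)=h(x)-\frac1{\|U'\|_2^2}\int_\R U'(y-h(x))
\big\{u(\eta)(x,y)-\tfrac12\big\}dy.
\end{equation}
The \emph{height process} is the Markov chain $(\eta_{n\tau},h_n)$ with
$h_{n+1}=R(\eta_{(n+1)\tau},h_n)$. Its transition operator is denoted by
$\PP$.

\begin{lem}\label{lem:step}
Suppose $[\bar h]\ls r$ and $|u_0-\rho_{\bar h}|\ls r$. The following hold
w.o.p.\\
{\rm (1)} $|u_t-\rho_{\bar h}|\ls r$ for $t\le\tau$.\\
{\rm (2)} Let $\tau/2\le t\le\tau$ and $h'=R(\eta_t,h)$. At every $x$ with
$|h(x)-\bar h(x)|\ls r$,
$$
|h'(x)-\bar h(x)|\ls r,\qquad \sup_y|u_t(x,y)-U(y-h'(x))|\ls\theta_0.
$$
If $|h-\bar h|\ls r$ everywhere, then $|u_t-\rho_{h'}|\ls\theta_0$.\\
{\rm (3)} If $(\eta_0,h)$ is good, then $|h_1-Q_1h|\ls\theta$.
\end{lem}

\begin{proof}
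We work near a point $x_0$ and translate so that $\bar h(x_0)=0$. By finite
speed we may assume that $\phi=u_0-U(y)$ satisfies $|\phi|\ls r$ everywhere.
The linearized flow $e^{t\De_x}S_t$ is bounded, so Duhamel's formula gives
$$
|\Phi_tu_0-U(y)-e^{t\De_x}S_t\phi|\ls r^2,\qquad t\le\tau.
$$
With Proposition \ref{prop:hydro}, this proves (1). Set
$k(x)=-\|U'\|_2^{-2}e^{t\De_x}\lan U',\phi(x,\cdot)\ran$. For $t\ge\tau/2$ we
have $|k|+|\nabla k|\ls r$, and \eqref{eq:gap} and \eqref{eq:par} yield
$$
|u_t-U(y-k(x))|\ls\theta_0
$$
near $x_0$. Since $\int U'(y-h)\{U(y-k)-\frac12\}dy
=(h-k)\|U'\|_2^2+O((h-k)^2)$, we obtain $|h'(x)-k(x)|\ls\theta_0$.
This proves (2); the smoothing in $\rho_{h'}$ costs $O(\sqrt b)$.

For (3), take $\bar h=h$. Then $|\phi+U'(y)e^{b\De_x}h|\ls\theta$ within
distance $\ell^3$ of $x_0$. Hence $|k-Q_1h|\ls\theta$ at $x_0$ when $t=\tau$.
\end{proof}

The conclusions are deterministic consequences of the event in Proposition
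\ref{prop:hydro}. They are also local: at a point $z$, they use the hypothesis
only within distance $\ell^3$ of $z$ and, if $h'(x)$ is involved and $U'$ is
not negligible at $z$, of $(x,h(x))$. In particular, a region where $u$ is
within $\ls r$ of $\a_i$ relaxes to within $\ls\theta_0$ of $\a_i$.

We say that a state is \emph{good in a ball} if the two defining bounds hold
in this ball and in its projection on $e^\perp$.

\begin{lem}\label{lem:ext}
A state which is good in a ball of radius $\varrho\ge\ell^3$ coincides, in the
concentric ball of radius $\varrho/2$, with a good state.
\end{lem}

\begin{proof}
Extend $h$ from the projection of the ball. Take a $1$-Lipschitz cutoff
$0\le g\le1$, equal to $1$ near the smaller ball and supported in the
concentric ball of radius $2\varrho/3$. Divide the lattice into cubes of side
about $\e^{1/2}$. Keep $\eta$ in the cubes on which $g=1$. In each other cube,
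place particles so that their density is as close as possible to $g$ times the
density of $\eta$, plus $(1-g)\rho_h$. The new value of $u$ is
$gu(\eta)+(1-g)\rho_h+O(b)$.
\end{proof}

\subsection{Tame functions}

The lattice is not invariant under arbitrary translations. We therefore allow
it to be $\e\Z^d+\om$ with an offset $|\om|\ls\e$, and let $\eta_z$ denote the
occupation of $z+\om$. The offset does not change in time, and all the
estimates above are uniform in it. Translating a state by any vector of $\R^d$
changes the dynamics only through $\om$, and the dynamics is
$\e\Z^d$-periodic in $\om$.

Given a family of variables, such as $h(x)$, $\eta_z$ or the components of
$\om$, a \emph{polynomial of order $J$} is a superposition of products of at
most $J$ variables. The superposition is taken with a signed measure of total
variation at most $\e^{-J}$, and all points $x,z$ lie in the ball of radius
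$\e^{-J}$. The points $x$ which occur form its \emph{support}. We always take
$J$ independent of $\e$.

Let $\La=\e^{-1-2/\de}$ and
$$
\|h\|=\frac{|h(0)|}\La+\frac{[h]}r,\qquad
\mathcal H=\{h:\|h\|\ls1\}.
$$
Thus $\mathcal H$ stands for the family of balls $\{\|h\|\le\ell^C\}$.
A function $G$ is \emph{approximable} on such a family of domains if
$|G|\ls\e^{-A_0}$ there for some $A_0$, and if for all $A$ and $C$ there are
$J$ and a polynomial of order $J$ which is within $\e^A$ of $G$ on the domain
with exponent $C$. We use two cases.
\begin{itemize}
\item A function of $h$ is \emph{tame} if it is approximable on $\mathcal H$
by polynomials in $h$. It may depend on $\om$, but the polynomials may not.
\item A function of $(\eta,h,\om)$ is \emph{locally tame} if, uniformly in
$\bar h\in\mathcal H$, it is approximable by polynomials in $(\eta,h,\om)$ on
the set $\mathcal G(\bar h)$ of good states with $|h-\bar h|\ls r$.
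\end{itemize}
Tame functions are locally tame. Both classes are closed under sums of
$\e^{-C}$ uniformly (locally) tame terms. We write
$(Q_tG)(h)=G(Q_th)$. For $t\le\La^2$, this operator preserves tameness and
bounds of the form $|G|\ls X$ on $\mathcal H$, and it enlarges the supports of
the approximating polynomials by $\ls\sqrt t$.

The point of these definitions is the following elementary fact.

\begin{lem}\label{lem:markov}
Let $G$ be approximable on the balls of radius $\ell^C$ of a norm $\|\cdot\|$,
by polynomials in variables which are affine functions on the space.
If $|G|\ls X$ on these balls, then, up to a negligible error,
$$
|G(\xi)-G(\xi')|\ls X\|\xi-\xi'\|.
$$
\end{lem}

\begin{proof}
Extend the segment from $\xi$ to $\xi'$ by length $1$ at both ends. It remains
in a ball with a larger exponent. On it, $G$ is within $\e^A$ of a polynomial
$g$ in one variable, whose degree $J$ does not depend on $\e$. Markov's
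inequality (\cite{BE}, Theorem 5.1.8) gives $\max|g'|\le J^2\max|g|$ on every
interval of length at least $2$.
\end{proof}

\subsection{Loss of memory}

Let $\Pi$ be the operator which resamples the configuration given the height,
and define
$$
\Pi\Psi(\eta,h)=E^{\nu_{\rho_h}}[\Psi(\cdot,h)],\qquad
B=(1-\Pi)\PP,\qquad T_nF=\Pi\PP^nF.
$$
We apply $T_n$ to functions $F$ of $h$ only. Thus $T_nF(h)$ is the expectation
of $F(h_n)$ when the process starts from $\nu_{\rho_h}$, and $T_0F=F$.
Note that $\Pi B=0$. Since $\PP=\Pi\PP+B$, we have for $M\le n$
\begin{equation}\label{eq:MZ}
\PP^n=\sum_{m=0}^{M-1}B^m\Pi\PP^{n-m}+B^M\PP^{n-M}
=\sum_{i=1}^M\PP^{n-i}\Pi\PP B^{i-1}+\PP^{n-M}B^M.
\end{equation}

\begin{prop}\label{prop:memory}
Let $\Psi$ be locally tame.\\
{\rm (1)} $\PP\Psi$ and $\Pi\Psi$ are locally tame. Moreover, $\Pi\Psi$ is
approximable on $\{|h-\bar h|\ls r\}$ by polynomials in $(h,\om)$.\\
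{\rm (2)} If $|\Psi|\ls X$ on $\mathcal G(\bar h)$, then for every fixed $m$,
up to a negligible error,
$$
|B^m\Psi|\ls\ze^{2m}X\quad\text{on }\mathcal G(\bar h).
$$
\end{prop}

\begin{proof}
\emph{Step 1.} To treat $\Pi\Psi$, replace $\Psi$ by an approximating
polynomial which is multilinear in $\eta$. Then $\Pi$ substitutes
$\rho_h(z+\om)$ for $\eta_z$. Taylor's formula in $h-\bar h$ and $\om$, to
order $k$, approximates $\rho_h(z+\om)$ with an error $\ls r^k+(\e/b)^k$.
This proves the claims about $\Pi\Psi$.

Put $\Psi'(\eta,h)=\Psi(\eta,R(\eta,h))$, so that $\PP\Psi=P_\tau\Psi'$. The
function \eqref{eq:R} is affine in $\eta$ and smooth in $h(x)$ and $\om$, and
the same Taylor expansion applies to it. Hence, for every $A$, there is a
polynomial $g$ with $|\Psi'-g|\le\e^A$ whenever $|h-\bar h|\ls r$ and
$(\eta,R(\eta,h))\in\mathcal G(\bar h)$. By Lemma \ref{lem:step}, this is
w.o.p.\ the case if $\eta$ is obtained by running the dynamics for a time in
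$[\tau/2,\tau]$ from a configuration with $|u-\rho_{\bar h}|\ls r$.

\emph{Step 2.} For $\tau/2\le t\le\tau$ and a profile $\rho$ on the lattice,
let
$$
G_t(\rho,h)=E^{\nu_\rho}[P_t\Psi'(\cdot,h)].
$$
We claim that $G_t$ is approximable by polynomials in $(\rho,h,\om)$ on the
domain $|\rho-\rho_{\bar h}|\ls r$, $|h-\bar h|\ls r$. These profiles take
values in $[0,1]$ because $0<\a_1<\a_2<1$.

By Step 1, we may replace $\Psi'$ by $g$, and so it suffices to consider a
monomial $\prod_{z\in S}\eta_z$. Given the graphical construction, its value
at time $t$ is a $\{0,1\}$-valued function of $\eta$ on $I_t(S)$. The
$\nu_\rho$-expectation of this function is multilinear in $\rho$, and its
partial derivatives of order $k$ are bounded by $2^k$. We expand around
$\rho_{\bar h}$ to order $k-1$ and average. By Lemma \ref{lem:dual}, the
coefficients have total mass at most a power of $1/\e$, and the remainder is
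$$
\ls r^kE|I_t(S)|^k\ls(re^{C_0\tau})^k\le r^{k/2}.
$$
Since $k$ is arbitrary, the claim follows.

\emph{Step 3.} Regard $h$ and $\om$ as parameters. The first identity in
\eqref{eq:MZ}, with $P_s,\Pi_0,B_0$ in place of $\PP,\Pi,B$, gives
\begin{equation}\label{eq:micro}
\PP\Psi=\sum_{m=0}^{M-1}B_0^m\big[G_{\tau-ms}(u(\cdot),h)\big]
+B_0^MP_{\tau-Ms}\Psi'.
\end{equation}
For $m\ge1$, $B_0^m$ is a sum of $2^m$ Markov operators with signs which add
up to zero. Each of them consists of $m$ factors $P_s$ and some factors
$\Pi_0$. By Proposition \ref{prop:hydro}, each of them w.o.p.\ leads from
$\eta$ to a configuration $\eta'$ with
\begin{equation}\label{eq:words}
|u(\eta')-e^{ms\De}u(\eta)|\le C_m(\e^{c_0}+s+b^2/s)\le C_m'\e^{c_0}.
\end{equation}
In particular, the bound $|u-\rho_{\bar h}|\ls r$ is preserved.

We may therefore replace $\Psi'$ by $g$ in the last term of
\eqref{eq:micro}. By Lemma \ref{lem:resample}, that term is $O(\e^A)$ if $M$
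is large enough. In the other terms we replace $G_{\tau-ms}$ by a polynomial,
and note that $u$ is linear in $\eta$. The operator $\Pi_0$ does not increase
the degree. Also $P_s$ maps a polynomial to a polynomial up to an arbitrary
power of $\e$, because the backward exploration of boundedly many sites meets
more than $k$ marks with probability $O(s^k)$. Thus $\PP\Psi$ is locally
tame, and (1) is proved.

\emph{Step 4.} If $|\Psi|\ls X$ on $\mathcal G(\bar h)$, then $|G_t|\ls X$ on
the domain of Step 2, up to a negligible error. By Lemma \ref{lem:markov},
$G_t$ is Lipschitz in $\rho$ for the supremum norm, with constant $\ls X/r$.
By \eqref{eq:words}, each term with $1\le m<M$ in \eqref{eq:micro} is then
$\ls X\e^{c_0}/r\le\ze^2X$. The term with $m=0$ is $G_\tau(u(\eta),h)$, whereas
$\Pi\PP\Psi=G_\tau(\rho_h,h)$. On good states their difference is
$\ls X\theta/r=\ze^2X$. This proves (2) for $m=1$. Since $B\Psi$ is locally
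tame by (1), we can iterate.
\end{proof}

Since $B$ annihilates constants, $X$ in (2) may be taken to be a bound on the
oscillation of $\Psi$ on $\mathcal G(\bar h)$.

We next pass from small perturbations of a given height to all of
$\mathcal H$, where heights vary by much more than the width of the layer.

\begin{lem}\label{lem:base}
For each fixed $m$, the operator $T_m$ preserves tameness, and it enlarges the
supports of the approximating polynomials by $\ls1$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:step}, the height stays in $\mathcal H$ w.o.p. So it is
enough to treat monomials in $h$, and hence the moments
$$
E\prod_{i=1}^j\{h_m(x_i)-h(x_i)\}
$$
for the process started from $\nu_{\rho_h}$. Split the points $x_i$ into
clusters of diameter at most $j\ell^3$, at mutual distances at least $\ell^3$.
By finite speed, the increments in different clusters are independent up to a
negligible error. Thus the moment factorizes, and we may assume that there is
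a single cluster. The moment $g(h,\om)$ then depends, up to a negligible
error, only on $h$ in a disc $S$ of radius $\ls1$ around $x_1$.

By Proposition \ref{prop:memory}(1) with $\bar h=0$, $g$ is approximable on
$\{|h|\ls r\}$ by polynomials in $(h,\om)$. It is also $\e\Z^d$-periodic in
$\om$. A polynomial in $\om$ of degree $J$ which is within $\e^A$ of a
constant on the grid $\e\{-J,\dots,J\}^d$ is within $C_J\e^A$ of this constant
on $\e[-1,1]^d$, by Lagrange interpolation. Therefore $g(h,\om)-g(h,0)$ is
negligible for $|h|\ls r$.

For general $h\in\mathcal H$, translate the system by $-h(x_1)e$. This changes
$h$ to $h-h(x_1)$ and otherwise affects only the offset. Since
$|h-h(x_1)|\ls r$ on $S$, we obtain, up to a negligible error,
$$
g(h,\om)=g\big((h-h(x_1))1_S,0\big).
$$
The right hand side is approximable by polynomials in $h$ supported in $S$.
\end{proof}

\section{Induction on scales}\label{sec:4}

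We prove in this section that the height follows the heat equation on every
polynomial scale. In $n$ steps, an interface of slope $r$ can move by about
$r\sqrt n$. The error will be smaller than this by the factor $\ze$, uniformly
in $n$.

\begin{theorem}\label{thm:scales}
The following statements hold for $1\le n\le L^2$.
\begin{itemize}
\item[{\rm (a)}$_n$] If the height process starts from a good state
$(\eta,h)$, then w.o.p., for all $1\le t\le n$,
$$
|u_{t\tau}-\rho_{h_t}|\le\theta,\qquad
|h_t-Q_th|\ls\ze r\sqrt n,\qquad [h_t-Q_th]\ls\ze r.
$$
\item[{\rm (b)}$_n$] If $F$ is tame and $t\le n$, then $\PP^tF$ is locally
tame and $T_tF$ is tame. Moreover, $T_t$ enlarges the supports of the
approximating polynomials by $\ls\sqrt n$.
\end{itemize}
\end{theorem}

For $n=1$, these statements follow from Lemma \ref{lem:step}, Proposition
\ref{prop:memory} and Lemma \ref{lem:base}. Put $q=\lfloor\ze^{-1/2}\rfloor$.
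We assume (a)$_n$ and (b)$_n$, and prove (a)$_{n'}$ and (b)$_{n'}$ for
$n\le n'\le\min\{qn,L^2\}$. Since $q$ and $L$ are bounded below and above,
respectively, by fixed powers of $1/\e$, the number of induction steps is
bounded independently of $\e$. The exponents hidden in $\ls$ may therefore
increase at each step.

\subsection{Consequences of the induction hypothesis}

Apply (a)$_n$ to at most $q$ consecutive blocks of steps. As long as $[h_t]$
is at most twice its initial bound, each block adds $\ls\ze r$ to
$[h_t-Q_th]$. Since $q\ze\le\ze^{1/2}$, we see that w.o.p.\ the state remains
good, with $|u_{t\tau}-\rho_{h_t}|\le\theta$, and that
\begin{equation}\label{eq:crude}
[h_t-Q_th]\ls q\ze r,\qquad t\le qn.
\end{equation}
In the same way, if $h\in\mathcal H$, then $h_t$ remains in $\mathcal H$ for
$t\le n'$.

Let $G$ be tame and $t\le n$. By (b)$_n$, the function $\PP^{t-M-1}G$ is
locally tame. Hence \eqref{eq:MZ} and Proposition \ref{prop:memory}(2) show
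that for every $A$ there is $M$ such that, on good states with
$h\in\mathcal H$,
\begin{equation}\label{eq:trunc}
\PP^tG=\sum_{m=0}^{M\wedge t}B^mT_{t-m}G+O(\e^A).
\end{equation}

Finally, (a)$_n$ gives $\|h_t-Q_th\|\ls\ze$ w.o.p. By Lemma \ref{lem:markov},
if $G$ is tame and $X$ is a power of $\e$, then
\begin{equation}\label{eq:gain}
|G|\ls X\text{ on }\mathcal H\quad\Longrightarrow\quad
|(T_t-Q_t)G|\ls\ze X\text{ on }\mathcal H,\qquad t\le n.
\end{equation}

\subsection{Propagation of tameness}

We prove (b)$_{n'}$. Let $F$ be tame with $|F|\ls X$ on $\mathcal H$, where
$X$ is a power of $\e$. Let $t\le n'$ and $A>0$. We claim that, on good states
with $h\in\mathcal H$,
\begin{equation}\label{eq:duh}
\PP^tF=Q_tF+\Psi+\sum_{j\le Cq}\PP^{s_j}G_j+O(\e^A).
\end{equation}
Here $\Psi$ is locally tame with $\Pi\Psi=0$, and $s_j\le t$. The $G_j$ are
uniformly tame and satisfy $|G_j|\ls\ze X$ on $\mathcal H$, and their supports
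lie within $\ls\sqrt{n'}$ of that of $F$.

Divide $[0,t]$ into at most $q$ intervals $[t_j,t_{j+1}]$ of lengths
$n_j\le n$. Then
$$
\PP^tF-Q_tF=\sum_j\PP^{t_j}(\PP^{n_j}-Q_{n_j})F_j,\qquad
F_j=Q_{t-t_{j+1}}F.
$$
The $F_j$ are tame and $|F_j|\ls X$. By \eqref{eq:trunc},
$$
(\PP^{n_j}-Q_{n_j})F_j=(T_{n_j}-Q_{n_j})F_j
+\sum_{m=1}^{M\wedge n_j}B^mT_{n_j-m}F_j+O(\e^{A'})
$$
on good states, where $A'$ is as large as we wish. The first term on the right
is one of the $G_j$, by (b)$_n$ and \eqref{eq:gain}.

For the other terms, put $G=T_{n_j-m}F_j$, which is tame with $|G|\ls X$. The
second identity in \eqref{eq:MZ}, with $k=M\wedge t_j$, gives
$$
\PP^{t_j}B^mG=\sum_{i=1}^k\PP^{t_j-i}\big(\Pi\PP B^{i+m-1}G\big)
+\PP^{t_j-k}B^{k+m}G.
$$
Expanding $B=\PP-\Pi\PP$, we see that $\Pi\PP B^{i+m-1}G$ is a linear
combination of products of the operators $T_l$, $l\le2M$, applied to $G$. It
is therefore tame by Lemma \ref{lem:base}. Since $i+m-1\ge1$, it is
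$\ls\ze^2X$ by Proposition \ref{prop:memory}(2). So these functions are among
the $G_j$ as well. If $k=M$, the last term is $O(\e^{A'})$ for large $M$. If
$k=t_j$, it equals $B^{k+m}G$, which is locally tame and annihilated by $\Pi$,
and we include it in $\Psi$. This proves \eqref{eq:duh}.

Now apply \eqref{eq:duh} to each term $\PP^{s_j}G_j$, and repeat. After $k$
rounds there remain $\ls q^k$ terms of the form $\PP^{s'}G$, each with
$|G|\ls\ze^kX$. Their sum is $\ls\ze^{k/2}X$, which is $O(\e^A)$ for a $k$
independent of $\e$. The accumulated error is also $O(\e^A)$ if we use
\eqref{eq:duh} with a sufficiently larger exponent.

Up to $O(\e^A)$, the function $\PP^tF$ is thus the sum of a tame function and
of a locally tame function annihilated by $\Pi$. Hence $\PP^tF$ is locally
tame. Applying $\Pi$, we see that $T_tF$ is tame. In the $k$ rounds the
support grows by $\ls\sqrt{n'}$. This proves (b)$_{n'}$.

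\subsection{The drift of the height}

The next lemma is the place where we need the symmetry (A3) of the dynamics,
and not only that of $f$.

\begin{lem}\label{lem:drift}
Assume {\rm (a)}$_n$ and {\rm (b)}$_n$. Let $(\eta,h)$ be good,
$x\in\R^{d-1}$, and let $g$ be an affine function with $|\nabla g|\ls r$. Then
$$
\big|E[h_n(x)]-Q_nh(x)\big|\ls\ze\sqrt n\,\big([h-g]_S+\ze r\big),
$$
where $S$ is a disc of radius $\ls\sqrt n$ centered at $x$.
\end{lem}

\begin{proof}
After a translation, we may assume $x=0$ and $h(0)=0$. We may also assume
$g(0)=0$. Let $F(h)=h(0)$ and $e_t=(T_t-Q_t)F$ for $t\le n$. By (a)$_n$,
$|e_t|\ls\ze r\sqrt n$ on $\mathcal H$. By (b)$_n$, $e_t$ is tame, with
approximating polynomials supported in such a disc $S$.

Suppose that $\om=0$. The transformation
$$
\eta_z\mapsto1-\eta_{-z},\qquad h(x)\mapsto-h(-x)
$$
commutes with the dynamics by (A3). It commutes with \eqref{eq:R} because $U'$
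is even. It fixes $g$ and preserves $\nu_{\rho_g}$. For the process started
from $\nu_{\rho_g}$, the law of $h_n(0)$ is therefore symmetric, and
$e_n(g)=0$. A tame function depends only negligibly on $\om$, so $e_n(g)$ is
negligible for every offset.

Extend $h-g$ from $S$ to a function $w$ with $[w]=[h-g]_S$. Then
$\|w\|=[h-g]_S/r$. Up to negligible errors, $e_n(h)=e_n(g+w)$, and Lemma
\ref{lem:markov} gives
$$
|e_n(h)|\ls\ze r\sqrt n\,\|w\|=\ze\sqrt n\,[h-g]_S.
$$

By \eqref{eq:trunc}, the quantity to be estimated differs from $e_n(h)$ by
$\sum_{m=1}^{M\wedge n}B^mT_{n-m}F+O(\e^A)$. The oscillation of
$T_{n-m}F=Q_{n-m}F+e_{n-m}$ on $\mathcal G(h)$ is $\ls r\sqrt n$. By
Proposition \ref{prop:memory}(2), the sum is $\ls\ze^2r\sqrt n$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:scales}}

It remains to prove the last two bounds in (a)$_{n'}$. Write $t=t_0+kn$ with
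$0\le t_0<n$ and $k\le n'/n\le q$. Put $t_j=t_0+jn$ and
$w_j=h_{t_{j+1}}-Q_nh_{t_j}$. Then
\begin{equation}\label{eq:sum}
h_t-Q_th=Q_{kn}(h_{t_0}-Q_{t_0}h)+\sum_{j=0}^{k-1}Q_{(k-1-j)n}w_j.
\end{equation}
The first term satisfies the required bounds by (a)$_n$. For the same reason,
w.o.p.,
$$
|w_j|\ls\ze r\sqrt n,\qquad[w_j]\ls\ze r.
$$

Let $m_j$ be the conditional expectation of $w_j$ given the past up to step
$t_j$. For $j\ge1$, we apply Lemma \ref{lem:drift} with $g$ the tangent affine
function of $Q_{t_j}h$ at $x$. Since $|\nabla^2Q_{t_j}h|\ls r/\sqrt{jn}$, the
bound \eqref{eq:crude} gives
$$
[h_{t_j}-g]_S\ls rj^{-1/2}+q\ze r\ls rj^{-1/2}.
$$
For $j=0$ we take $g=0$. Thus, w.o.p.,
\begin{equation}\label{eq:mj}
|m_j|\ls\ze r\sqrt n\,(1+j)^{-1/2}.
\end{equation}

At a given point, the $m_j$ contribute $\ls\ze r\sqrt{nk}$ to \eqref{eq:sum}.
The $w_j-m_j$ are martingale differences, and they contribute
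$\ls\ze r\sqrt{nk}$ w.o.p., by truncation and Azuma's inequality. Note that
$nk\le n'$.

For the seminorm, the term with $j=k-1$ is $\ls\ze r$. For the other terms we
use $\|\nabla Q_{in}w\|_\infty\le C\|w\|_\infty/\sqrt{in}$. By \eqref{eq:mj},
the contribution of the $m_j$ to the gradient is
$$
\ls\ze r\sum_{j=0}^{k-2}(1+j)^{-1/2}(k-1-j)^{-1/2}\ls\ze r.
$$
By Azuma's inequality, that of the martingale differences is w.o.p.
$$
\ls\ze r\Big(\sum_{j=0}^{k-2}\frac1{k-1-j}\Big)^{1/2}\ls\ze r.
$$
The terms with $j\le k-2$ are smooth, with derivatives bounded by powers of
$1/\e$. A union bound over a fine grid therefore makes these estimates uniform
in $x$. This proves (a)$_{n'}$ and completes the induction. \qed

\section{Motion by mean curvature}\label{sec:5}

We return to the torus of side $L$. We first treat a curved interface during a
short macroscopic time, and then iterate by monotonicity.

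\subsection{One step for a curved interface}

Let $\Sigma$ be the dilation by $L$ of a smooth closed hypersurface which
bounds a region of $\T^d$. Constants may depend on the tubular radius and the
$C^3$ norm of that hypersurface. Let $D$ be the signed distance from $\Sigma$,
and let $\pi$ be the nearest point projection on $\Sigma$. A function composed
with $\pi$ is set to $0$ outside the tubular neighborhood; there $U(D)$ is
equal to $\a_1$ or $\a_2$ up to a negligible error. Put
$$
n_*=\lfloor\ze^{1/2}r^2L^2/\tau\rfloor,\qquad t_*=n_*\tau.
$$
By \eqref{eq:L} and the choice of the parameters, $\ze r^2L$ is at least a
positive power of $1/\e$.

\begin{prop}\label{prop:curved}
Suppose $|u_0-U(D)|\ls\theta$ on the torus. Then, w.o.p., for each
$1\le n\le n_*$ there is a function $a_n$ on $\Sigma$ such that
\begin{equation}\label{eq:curved}
|u_{n\tau}-U(D-a_n\circ\pi)|\ls\theta_0,\qquad
|a_n+n\tau\De D|\le\ze^{1/2}t_*/L.
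\end{equation}
Moreover, $|u_t-U(D)|\ls r$ on $\{|D|\ge rL\}$ for all $t\le t_*$.
\end{prop}

\begin{proof}
For $z_0\in\Sigma$, use coordinates with origin $z_0$ and $e=\nabla D(z_0)$.
In the ball of radius $2rL$, $\Sigma$ is the graph of a function $h^{z_0}_0$
with slope $O(r)$, and $|U(D)-U(y-h^{z_0}_0(x))|\le Cr^2$. Define $h_n^{z_0}$
from $h_0^{z_0}$ by \eqref{eq:R}, and set $a_n(z_0)=h_n^{z_0}(0)$. Let $E_n$
be the event that for all $j\le n$,
\begin{gather*}
|u_{j\tau}-U(D-a_j\circ\pi)|\le r,\qquad |a_j|\le r^2L,\\
|a_j(z_0)-a_j(z_1)|\le r\quad\text{if }|z_0-z_1|\le2.
\end{gather*}
The event $E_0$ is sure. We bound the probability of
$E_{n-1}\setminus E_n$. Throughout, we assume the conclusion of Proposition
\ref{prop:hydro} at every step and on the whole torus.

\emph{Step 1. Goodness in a chart.} Fix $z_0$ and $j\le n-1$, and work on
$E_{n-1}$. In the ball of radius $2rL$ we have $\nabla D-e=O(r)$, so the
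function $D-a_j\circ\pi-y$ varies by at most $Cr(1+|z-z'|)$ between two points
$z,z'$. Solving $D=a_j\circ\pi$ for $y$ up to an error $O(r)$, we find a
function $g_j$ with $[g_j]\le Cr$ and $|u_{j\tau}-U(y-g_j(x))|\le Cr$ in this
ball.

We apply Lemma \ref{lem:step}(2) with $\bar h=g_j$. If
$|h_j^{z_0}(x)-g_j(x)|\ls r$ at a point $|x|\le rL$, then
\begin{equation}\label{eq:line}
|u_{(j+1)\tau}(x,y)-U(y-h^{z_0}_{j+1}(x))|\ls\theta_0,\qquad|y|\le rL.
\end{equation}
If $j+1\le n-1$, this in turn gives $|h_{j+1}^{z_0}(x)-g_{j+1}(x)|\le Cr$.
By induction, \eqref{eq:line} holds for all $j\le n-1$. Consequently, the
states $\xi_j=(\eta_{j\tau},h_j^{z_0})$, $0\le j\le n$, are good in the ball
of radius $rL/2$, with exponents which do not depend on $j$.

Taking $x=0$ in \eqref{eq:line} for all $z_0$, and using Lemma \ref{lem:step}
in the pure phases for $|D|\ge rL$, we obtain on $E_{n-1}$ the first bound in
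\eqref{eq:curved}.

\emph{Step 2. Transfer of Theorem \ref{thm:scales}.} Let $F\ge0$ be a
polynomial in $h$ supported in $\{|x|\le3\}$, and fix $A$. For $1\le j\le n_*$,
let $W_j$ be the sum in \eqref{eq:trunc} for $\PP^jF$, with each $T_{j-m}F$
replaced by a sufficiently accurate polynomial. Put $W_0=F$. On good states of
the infinite system,
\begin{equation}\label{eq:W}
W_j=\PP^jF+O(\e^A),\qquad W_j\ge-O(\e^A),\qquad
\PP W_{j-1}=W_j+O(\e^A).
\end{equation}

By (b)$_{n_*}$ and finite speed, $W_j$ and $\PP W_{j-1}$ depend, up to
negligible errors, only on $h$ in a disc of radius
$\ls\sqrt{n_*}\le\ze^{1/4}rL$ and on $\eta$ within distance $\ls1$ of its
graph. By Lemma \ref{lem:ext}, the last two relations in \eqref{eq:W}
therefore hold for the states $\xi_j$ of Step 1. Hence
\begin{align*}
E[W_{n-j-1}(\xi_{j+1});E_{j+1}]
&\le E[W_{n-j-1}(\xi_{j+1});E_j]+O(\e^A)\\
&\le E[W_{n-j}(\xi_j);E_j]+O(\e^A).
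\end{align*}
Iterating, and using that $A$ is arbitrary, we obtain up to a negligible error
\begin{equation}\label{eq:transfer}
E[F(h_n^{z_0});E_{n-1}]\le\PP^nF(\tilde\eta,\tilde h),
\end{equation}
where $(\tilde\eta,\tilde h)$ is a good extension of $\xi_0$.

\emph{Step 3. Conclusion.} Near the origin, $\tilde h$ describes $\Sigma$. It
vanishes at $0$ together with its gradient, and
$\De\tilde h(0)=-\De D(z_0)$. Its second and third derivatives are $O(L^{-1})$
and $O(L^{-2})$. For $|x|\le3$, it follows that
$$
|Q_n\tilde h(0)+n\tau\De D(z_0)|\ls t_*^{3/2}/L^2\le rt_*/L,\qquad
|\nabla Q_n\tilde h(x)|\ls\ze^{1/4}r.
$$
We apply \eqref{eq:transfer} to $F=(h(0)-Q_n\tilde h(0))^{2k}$ and to
$F=(h(x)-h(0))^{2k}$. By (a)$_{n_*}$, the right hand sides are
$\ls(\ze r\sqrt{t_*})^{2k}$ and $\ls(\ze^{1/4}r)^{2k}$, respectively. Note
that $\ze r\sqrt{t_*}\le2\ze^{3/4}t_*/L$. Since $k$ is arbitrary, Chebyshev's
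inequality shows that, outside an event of negligible probability, on
$E_{n-1}$,
\begin{equation}\label{eq:final}
|a_n(z_0)+n\tau\De D(z_0)|\le\ze^{5/8}t_*/L,\qquad
|h_n^{z_0}(x)-h_n^{z_0}(0)|\le\ze^{1/8}r.
\end{equation}

We impose \eqref{eq:final} for $z_0$ and $x$ in grids of mesh $\e$. By
\eqref{eq:line}, the heights are determined by $u_{n\tau}$ up to errors
$\ls\theta_0$, and $u_{n\tau}$ has Lipschitz constant $O(1/b)$. So
\eqref{eq:final} extends to all $z_0$ and all $|x|\le3$, with an additional
error $\ls\theta_0$. This gives the second bound in \eqref{eq:curved}, and
hence $|a_n|\le Ct_*/L\le r^2L$.

If $z_1\in\Sigma$ and $|z_1-z_0|\le2$, the point
$z_1+a_n(z_1)\nabla D(z_1)$ has coordinates $|x|\le3$ and
$y=a_n(z_1)+O(1/L)$ in the chart at $z_0$. At this point,
$|u_{n\tau}-1/2|\ls\theta_0$. By \eqref{eq:line},
$|a_n(z_1)-h_n^{z_0}(x)|\ls\theta_0$, and so $|a_n(z_1)-a_n(z_0)|\le r$.

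Thus $E_{n-1}\setminus E_n$ has negligible probability, uniformly in
$n\le n_*$. Summing over $n$ proves \eqref{eq:curved}. The last assertion
follows from Lemma \ref{lem:step}(1).
\end{proof}

\subsection{Comparison with smooth flows}

We first record the generation of the pure phases. Let $\phi_t$ be the flow of
$\dot m=f(m)$. For each $m_*<1/2$, we have
$\phi_t(m)\le\a_1+Ce^{-\ga t}(m-\a_1)_+$ for $m\le m_*$. By Proposition
\ref{prop:hydro}, the comparison principle and finite speed, a bound $u\le m$
on a ball implies w.o.p.\ the bound $u\le\phi_t(m)+2\e^{c_0}$ at time
$t\le\tau$, on the ball with radius reduced by $\ell^3$. We iterate this, and
argue in the same way from the trivial bounds $0\le u\le1$. This gives the
following.

\begin{lem}\label{lem:gen}
W.o.p., $\a_1-\theta/2\le u_t\le\a_2+\theta/2$ for $\ell^2\le t\le CK$.
If $u_{t_0}\le m_*<1/2$ on a ball of radius $cL$, then w.o.p.\
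$u_t\le\a_1+\theta/2$ on the concentric ball of radius $cL/2$, for
$t_0+\ell^2\le t\le t_0+2\ell^2$.
\end{lem}

The next proposition is stated in macroscopic variables. Put
$m_0=(\a_1+1/2)/2$.

\begin{prop}\label{prop:avoid}
Let $\mathcal M_t$, $t\in[t_1,t_2]$, be smooth closed hypersurfaces of $\T^d$
moving by mean curvature. Let $t_N\ge t_1$ and $t_N\to t_1$. Suppose that
w.o.p.\ $u^N(t_N,\cdot)\le m_*<1/2$ on a fixed neighborhood of
$\mathcal M_{t_1}$. Then there is $\varrho>0$ such that, w.o.p.,
$$
u^N(t,v)\le m_0\quad\text{if }\ t_N+\ell^2/K\le t\le t_2
\ \text{ and }\ \mathrm{dist}(v,\mathcal M_t)\le\varrho.
$$
\end{prop}

\begin{proof}
Define
$$
\mathsf d(t,v)=\mathrm{dist}(v,\mathcal M_t)-\varrho(t),\qquad
\varrho(t)=\varrho_0e^{-M(t-t_1)}.
$$
For small $\varrho_0$, this is the signed distance from the boundary of a
tube, and it is smooth near that boundary. Since $\mathcal M_t$ moves by mean
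curvature, $|(\partial_t-\De)\mathrm{dist}|\le C\,\mathrm{dist}$ near
$\mathcal M_t$ and off $\mathcal M_t$. We fix $M>C$, so that
\begin{equation}\label{eq:strict}
\partial_t\mathsf d-\De\mathsf d\ge c>0\quad\text{on }\{\mathsf d=0\}.
\end{equation}

Let $s_j=Kt_N+\ell^2+jt_*$ and $D_j(z)=L\mathsf d(s_j/K,z/L)$. We show that
w.o.p., for all $j$ with $s_j\le Kt_2$,
\begin{equation}\label{eq:below}
u_{s_j}\le U(D_j)+\theta.
\end{equation}
For $j=0$, this follows from Lemma \ref{lem:gen} if $\varrho_0$ is small.

Assume \eqref{eq:below} for $j$. By Proposition \ref{prop:hydro}, w.o.p.\
$u_{s_j}$ is within $\e^{c_0}$ of the function $\phi=\Phi_1u_{s_j-1}$, which
has a bounded Lipschitz constant and is bounded away from $1$. Fill the empty
sites of $\eta_{s_j}$ independently, with probabilities
$(U(D_j)-\phi)_+/(1-\phi)$. This yields $\eta'\ge\eta_{s_j}$ with
$$
u(\eta')=\max\{\phi,U(D_j)\}+O(\e^{c_0})=U(D_j)+O(\theta)
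$$
w.o.p. By (A2), the process is dominated after time $s_j$ by the process
started from $\eta'$, to which Proposition \ref{prop:curved} applies.
Therefore, w.o.p.,
$$
u_{s_{j+1}}\le U\big(D_j+t_*(\De D_j)\circ\pi+\ze^{1/2}t_*/L\big)+\theta/2.
$$

On $\{|D_j|\le rL\}$, Taylor's formula and \eqref{eq:strict} give
$$
D_{j+1}-D_j-t_*(\De D_j)\circ\pi\ge(c-o(1))t_*/L\ge\ze^{1/2}t_*/L.
$$
Outside this set, both profiles are negligibly close to the same $\a_i$. This
proves \eqref{eq:below} for $j+1$. The number of steps is at most a power of
$1/\e$, so \eqref{eq:below} holds w.o.p.\ for all $j$. The last assertion of
Proposition \ref{prop:curved} covers the intermediate times, and we may take
$\varrho=\varrho(t_2)/2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We use the following characterization of the level-set flow, due to Ilmanen
(\cite{I93}; see also \cite{I94}, Section 10). Let $Z_t\subset\T^d$, $t\ge0$,
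be closed sets. Suppose that every smooth motion by mean curvature
$\mathcal M_t$, $t\in[t_1,t_2]$, of closed hypersurfaces which is disjoint
from $Z_{t_1}$ at time $t_1$ remains disjoint from $Z_t$. Then $Z_t$ is
contained in the level-set flow of any closed set containing $Z_0$. The
level-set flow of $\{\psi_0\ge0\}$ is $\{\psi(t,\cdot)\ge0\}$.

Let $O$ be the set of points of $[0,\infty)\times\T^d$ which have a relatively
open neighborhood in which, w.o.p., $u^N\le m_0$ at all times
$t\ge\ell^2/K$. This set is relatively open. Let $Z_t=\{v:(t,v)\notin O\}$.

Suppose $\psi_0(v)<0$. Take a small sphere through $v$ in $\{\psi_0<0\}$, and
let it move by mean curvature for a short time. By (A4), Proposition
\ref{prop:avoid} applies with $t_N=0$, and shows that $(0,v)\in O$. Hence
$Z_0\subset\{\psi_0\ge0\}$.

Next suppose that $\mathcal M_{t_1}$ is disjoint from $Z_{t_1}$. By
compactness, the hypothesis of Proposition \ref{prop:avoid} holds with
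$t_N=t_1+\ell^2/K$. We extend the smooth flow slightly beyond $t_2$ and apply
the proposition. It shows that $\mathcal M_t$ is disjoint from $Z_t$ for all
$t\in(t_1,t_2]$.

Ilmanen's theorem now gives $\{\psi<0\}\subset O$. By compactness, w.o.p.\
$u^N\le m_0$ on a neighborhood of $\mathcal C\cap\{\psi<0\}$. Lemma
\ref{lem:gen} improves this to $|u^N-\a_1|\le\theta/2$ on
$\mathcal C\cap\{\psi<0\}$. The same argument, with particles and holes
exchanged, gives $|u^N-\a_2|\le\theta/2$ on $\mathcal C\cap\{\psi>0\}$.
Finally, by \eqref{eq:L}, $\theta\le N^{-\beta\de/2}$, and negligible
probabilities are $O(N^{-A})$ for every $A$. This completes the proof of
Theorem \ref{thm:main}. \qed

\end{document}
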